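\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\dal}{\square}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\uL}{\underline{L}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{remark}[lm]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lm}{section}
\begin{document}
\title[Lifespan up to a polynomial error]
{The lifespan of small solutions to semilinear wave equations
in an exterior domain, up to a polynomial error}
\author{Claude}
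\date{Autonomous unpublished manuscript}
\begin{abstract}
Outside a non-trapping obstacle in $\R^3$, solutions of size $\ve$ to a
quadratic wave equation $\dal u=F(\pa u)$ violating the null condition
are known to exist up to time $\exp((\tau_*-o(1))/\ve)$.
We determine their lifespan up to an additive error bounded by a power of
$1/\ve$. The formula comes from Borel summation of the radiation fields
of the perturbation series. In particular, the lifespan is asymptotic to
$C_*e^{\tau_*/\ve}$ with an explicit constant $C_*$.
No symmetry, sign, or non-degeneracy condition is imposed.
\end{abstract}
\maketitle

\section{Introduction}
Let ${\mathcal O}\subset\{x\in\R^3;\,|x|\le 1\}$ be a non-trapping obstacle
with smooth boundary, possibly empty, and let
$\Omega=\R^3\setminus\overline{\mathcal O}$. The subject of this paper is
the problem
\begin{align}
\label{eq} &\dal u=F(\pa u) && \text{for } t>0,\ x\in\Omega,\\
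\label{dc} &u=0 && \text{for } t>0,\ x\in\pa\Omega,\\
\label{id} &(u,\pa_tu)=\ve\vec f && \text{for } t=0,\ x\in\Omega.
\end{align}
Here $\dal=\pa_t^2-\Delta_x$, $\pa=(\pa_t,\nabla_x)$, $F$ is a real quadratic
form on $\R^4$ with symmetric bilinear form $F(\cdot,\cdot)$, and
$\vec f=(f_0,f_1)\in (C_0^\infty(\Omega))^2$. We put
$$
G(\theta)=F\bigl((-1,\theta)\bigr),\qquad a(\theta)=-G(\theta)/2
\qquad(\theta\in S^2).
$$
We always assume that $\vec f\not\equiv0$ and that the null condition fails,
that is, $G\not\equiv 0$. For $\ve>0$, the lifespan $T_\ve$ is the maximal
time of existence of the smooth solution.

Inserting $u=\sum_{j\ge1}\ve^ju_j$ into the equation gives the linear
Dirichlet problems
$$
\dal u_j=\sum_{i=1}^{j-1}F(\pa u_i,\pa u_{j-i}),
$$
with initial data $\vec f$ for $j=1$ and zero for $j\ge2$. Each $u_j$
is global. Define
$$
\cF_1(s,\theta)=\lim_{t\to\infty}(-t)(\pa_tu_1)\bigl(t,(t+s)\theta\bigr),
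\qquad \frac1{\tau_*}=\max_{\R\times S^2}a\cF_1 .
$$
Then $0<\tau_*<\infty$, and the set $\Sigma_*$ where the maximum is
attained is compact (see Lemma~\ref{Linear} below).
Keel, Smith and Sogge \cite{KSS} proved $T_\ve\ge e^{c/\ve}$ for some $c>0$.
Katayama and Kubo \cite[Theorem~1.1]{KK}, extending the results of John
\cite{J} and H\"ormander \cite{H87,H97} for the Cauchy problem, obtained
\begin{equation}\label{KKbound}
\liminf_{\ve\to+0}\ve\log T_\ve\ge\tau_* .
\end{equation}
They also showed that $\ve\log T_\ve\to\tau_*$ if ${\mathcal O}$ is the unit
ball, $F=c(\pa_tu)^2$, $f_0=0$, and $f_1$ is radial with $cf_1\ge0$
\cite[Theorem~1.2]{KK}.

Even the existence of this limit leaves $T_\ve$ undetermined by a factor
$e^{o(1/\ve)}$. Our aim is to find $T_\ve$ itself, for all $F$ and $\vec f$.
This requires the radiation fields of all the $u_j$. We shall see in
Proposition~\ref{Borel} that
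\begin{equation}\label{DefFj}
-t(\pa_tu_j)\bigl(t,(t+s)\theta\bigr)
=\cF_j(s,\theta)+\sum_{l=1}^{j-1}\cF_{j,l}(s,\theta)(\log t)^l+o(1)
\end{equation}
as $t\to\infty$, with smooth coefficients. We shall also see that the Borel
transform
\begin{equation}\label{DefB}
\cB(\zeta;s,\theta)=\sum_{j\ge1}\cF_j(s,\theta)\frac{\zeta^{j-1}}{(j-1)!}
\end{equation}
converges for small $|\zeta|$ and continues analytically along $[0,\tau_*)$.
Fix $S_0\ge3$ such that $a\cF_1\le 1/(2\tau_*)$ for $s\le-S_0$, and set
\begin{equation}\label{DefLambda}
\cF^\ve(s,\theta)=\int_0^{\tau_*-\ve}e^{-\zeta/\ve}\cB(\zeta;s,\theta)\,d\zeta,
\qquad
\Lambda_\ve=\max_{s\ge-S_0,\ \theta\in S^2}a\cF^\ve .
\end{equation}
Only linear problems enter this definition. Our main result holds under
the same hypotheses as \eqref{KKbound}.

\begin{theorem}\label{Main}
Let ${\mathcal O}$ be non-trapping, $G\not\equiv0$, and
$0\not\equiv\vec f\in(C_0^\infty(\Omega))^2$. Then there are positive
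constants $\nu$ and $\ve_0$ such that
\begin{equation}\label{MainEst}
\bigl|T_\ve-\exp(1/\Lambda_\ve)\bigr|\le\ve^{-\nu}
\quad\text{for } 0<\ve\le\ve_0 .
\end{equation}
\end{theorem}

Thus the error is at most a power of $\log T_\ve$. We do not try to
optimize $\nu$. Expanding $\Lambda_\ve$ in $\ve$, we obtain the following.

\begin{theorem}\label{Expansion}
Under the same assumptions,
\begin{equation}\label{Prefactor}
\lim_{\ve\to+0}e^{-\tau_*/\ve}\,T_\ve
=C_*:=\exp\Bigl(-\tau_*^2\max_{\Sigma_*}a\cF_2\Bigr).
\end{equation}
More generally, for every $J\ge1$,
\begin{equation}\label{AllOrders}
\log T_\ve=\Bigl(\max_{s\ge-S_0,\ \theta\in S^2}\ \sum_{j=1}^J\ve^ja\cF_j\Bigr)^{-1}
+O(\ve^{J-1}).
\end{equation}
If $\Sigma_*$ consists of a single non-degenerate maximum point, then
$e^{-\tau_*/\ve}T_\ve$ has a complete asymptotic expansion in powers of $\ve$.
\end{theorem}

For quasilinear Cauchy problems, Alinhac \cite{A1,A2} proved that the bound
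of John and H\"ormander is sharp under a non-degeneracy condition, and
\cite{A1} contains a complete expansion of the lifespan for an equation in
two space dimensions. Recently Ding, Hou and Yin \cite{DHY} proved the
analogue of \eqref{KKbound} for quasilinear equations outside planar convex
obstacles, together with its sharpness in a radial case. Kaabi \cite{Ka}
found the leading term of the lifespan for a semilinear model in one space
dimension.

The proof has three parts. First, we view the equation near the light cone
as a perturbed Riccati equation along outgoing rays, as is customary (see,
e.g., \cite{H97,KMS}). We solve it for \emph{complex} $\ve$, and Cauchy's
formula then yields the Borel summation.
Second, we follow the solution all the way to its blow-up along a slightly
tilted spacelike foliation. The tilt keeps the derivative along the rays
relatively small. The angular derivatives are kept subcritical by the
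argument behind Glaeser's inequality \cite{Gl}. The loss of derivatives is
overcome by interpolation with crude high order energy estimates, an idea
taken from work on big bang singularities (see Fournodavlos, Rodnianski and
Speck \cite{FRS}).
Third, we exclude earlier singularities inside the cone, using the estimate
of \cite{KSS}.

Sections~\ref{Notation} and \ref{Pre} contain notation and preliminaries.
The function $\cF^\ve$ is studied in Section~\ref{Rad}, and the blow-up in
Section~\ref{BlowUp}. Theorems~\ref{Main} and \ref{Expansion} are proved in
Sections~\ref{ProofMain} and \ref{ProofExp}.

The letter $C$, also when it appears as an exponent, stands for positive
constants independent of $\ve$, not necessarily the same at each occurrence.

\section{Notation}\label{Notation}
We write $r=|x|$, $\omega=x/r$, $\hat\omega=(-1,\omega)$, and
$$
s=r-t,\qquad h=\log t,\qquad L=\pa_t+\pa_r,\qquad \uL=\pa_t-\pa_r .
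$$
The integral curves of $L$ and $\uL$ are the outgoing and incoming rays.
Let $O=x\wedge\nabla_x$, $Z=(\pa,O)$, and
$|\varphi|_k=\sum_{|\alpha|\le k}|Z^\alpha\varphi|$. For $r\ge1$ we get an
equivalent quantity by using the fields $(\pa_t,\pa_r,O)$, which commute
with $L$ and $\uL$.

The gradient and the Laplacian on $S^2$ are $\nabla_\omega$ and
$\Delta_\omega$. The norm
$$
\|\varphi\|_{C^k}=\sum_{|\alpha|\le k}\sup_{\omega\in S^2}|(O^\alpha\varphi)(t,r\omega)|
$$
involves \emph{only the angular variables}, and is a function of $(t,r)$.
By interpolation we mean the inequality
$\|\varphi\|_{C^j}\le C\|\varphi\|_{C^i}^{1-\vartheta}\|\varphi\|_{C^k}^{\vartheta}$,
where $j=(1-\vartheta)i+\vartheta k$ and $0\le\vartheta\le1$.

Fix $R>1$ such that $\vec f=0$ for $|x|\ge R$. All solutions below vanish
for $s\ge R$. For $S\ge S_0$ we put $t_0=2(S+R)$, $h_0=\log t_0$, and
$$
\Pi=[-S,R]\times S^2,\qquad \cD=\{(t,x);\ t\ge t_0,\ s\ge-S\}.
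$$
We call $\cD$ the wave zone. In $\cD\cap\{s\le R\}$ we have
$2\le t/2\le r\le2t$, and $\pa_h=tL$ in the coordinates $(h,s,\omega)$.
Until the end of Section~\ref{BlowUp}, $S\ge S_0$ is arbitrary but fixed,
and constants may depend on it.

\section{Preliminaries}\label{Pre}
We use two known results. The first is contained in
\cite[Lemmas~3.1, 3.2 and Proposition~3.3~(1)]{KK}, and is classical if
${\mathcal O}=\emptyset$.

\begin{lm}\label{Linear}
The function $\cF_1$ is smooth and rapidly decreasing in $s$, and
$0<\tau_*<\infty$. For every $k$ we have
$|u_1|_k\le C_k\jb{t+r}^{-1}\jb{s}^{-2}$ on $[0,\infty)\times\overline\Omega$.
\end{lm}

The second follows from \cite[Theorems~2.3 and 4.1]{KSS}.

\begin{lm}\label{KSSlemma}
Let $w$ be smooth on $[0,t]\times\overline\Omega$, and suppose that it
vanishes on $\pa\Omega$, for large $|x|$, and for small times. Then, with
norms taken over $[0,t]\times\Omega$,
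\begin{multline*}
\sum_{|\alpha|\le N}\Bigl(\|Z^\alpha\pa w\|_{L^\infty L^2}
+\frac{\|\jb{x}^{-1/2}Z^\alpha\pa w\|_{L^2L^2}}{\sqrt{\log(2+t)}}\Bigr)\\
\le C_N\sum_{|\alpha|\le N}\bigl(\|Z^\alpha\dal w\|_{L^1L^2}
+\|Z^\alpha\dal w\|_{L^\infty L^2}\bigr).
\end{multline*}
\end{lm}

As in \cite[Lemma~2.4 and \S3]{KSS}, the Sobolev inequality on dyadic shells
gives, for $N\ge10$,
\begin{align}
\label{Sob} \jb{x}|g(x)|&\le C\sum_{|\alpha|\le2}\|Z^\alpha g\|_{L^2(\Omega)},\\
\label{Prod} \sum_{|\alpha|\le N}\|Z^\alpha F(g)\|_{L^2(\Omega)}
&\le C_N\sum_{|\alpha|\le N}\|\jb{x}^{-1/2}Z^\alpha g\|_{L^2(\Omega)}^2 .
\end{align}

We also use the standard local theory (see \cite{KSS,ST}). On any fixed
time interval, Picard iteration solves \eqref{eq}--\eqref{id} for small
$\ve\in\C$. The solution is smooth, and holomorphic in $\ve$ with Taylor
series $\sum\ve^ju_j$. In particular,
$$
z:=u-\ve u_1
$$
is $O(|\ve|^2)$ on that interval, together with each of its derivatives.

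The lateral boundary of $\cD$ is an outgoing cone, so the data at $t=t_0$
determine the solution in $\cD$. We keep the letter $u$ for this solution
even at times beyond $T_\ve$. It can be continued by the next lemma, in
which
\begin{equation}\label{Tilt}
\tau=\log t+\lambda(R-s),\qquad\lambda\ge0 .
\end{equation}

\begin{lm}\label{Cont}
Let $t'>0$, $s'<R$, $t'+s'\ge2$ and $\tau'>\log t'+\lambda(R-s')$. Let $u$
be a smooth solution of \eqref{eq} in $\{t\ge t',\,s\ge s',\,\tau<\tau'\}$
which vanishes for $s\ge R$. If $\pa u$ is bounded, then $u$ extends to a
smooth solution in a region of the same form with a larger $\tau'$.
\end{lm}
\begin{proof}
The time slices of the region are exteriors of balls whose radii grow with
speed at least $1$. The energy inequality on these slices, Moser's estimate
$\|F(g)\|_{H^k}\le C_k\|g\|_{L^\infty}\|g\|_{H^k}$, and Gronwall's lemma
bound all derivatives of $u$. So $u$ is smooth up to the surface
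$\tau=\tau'$. This surface is spacelike, since $L\tau>0$ and $\uL\tau>0$.
We extend the Cauchy data on it smoothly across $s=s'$ and solve locally.
The solution in $s\ge s'$ does not depend on the extension.
\end{proof}

Next we put
$$
v=ru,\qquad P=-\tfrac12\uL v,\qquad Q=Lv .
$$
Since $r\dal u=L\uL v-r^{-2}\Delta_\omega v$, equation \eqref{eq} reads
\begin{equation}\label{Null}
-2LP=\uL Q=r^{-1}\bigl(\Delta_\omega u+F(r\pa u)\bigr).
\end{equation}
With $Y=\bigl(Q/2,\,(Q/2-u)\omega+\nabla_\omega u\bigr)$ we have
\begin{equation}\label{DefY}
r\pa u=P\hat\omega+Y,\qquad
\|Y\|_{C^k}\le C_k\bigl(\|Q\|_{C^k}+\|u\|_{C^{k+1}}\bigr).
\end{equation}
Hence
\begin{gather}
\label{Ric} tLP=aP^2+\cR,\\
\label{DefR} \cR=-\frac t{2r}\bigl(\Delta_\omega u+2PF(\hat\omega,Y)+F(Y)\bigr)
-\frac sr\,aP^2 .
\end{gather}
Let $P_1$, $Q_1$, $Y_1$ be the quantities $P$, $Q$, $Y$ formed from $u_1$.
By Lemma~\ref{Linear}, $-2LP_1=\uL Q_1=r^{-1}\Delta_\omega u_1$ is $O(t^{-2})$
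in $\cD$, with all its $Z$-derivatives. An incoming ray spends a time at most
$(R+S)/2$ in $\{-S\le s\le R\}$. Integrating along rays, and noting that
$-r\pa_tu_1=P_1-Q_1/2$, we get
\begin{equation}\label{LinZone}
|P_1-\cF_1(s,\omega)|_k+|Q_1|_k+|Y_1|_k+|tLP_1|_k\le C_kt^{-1}
\quad\text{in }\cD .
\end{equation}

\begin{lm}\label{LogLoss}
Let $\ve\in\C$ be small. Suppose that $u$ is smooth in $\cD\cap\{t\le t_*\}$
and that
\begin{equation}\label{LogHyp}
\int_{t_0}^t\|\pa u(t')\|_{L^\infty(s\ge-S)}\,dt'\le K(1+\log h)
\quad\text{for } t_0\le t\le t_* .
\end{equation}
Then for each $k$ there is $C=C(k,K)$ such that, in this region,
\begin{align}
\label{zEst}
|t\pa z|_k+|rz|_k+t|L(rz)|_k+t|\cR-\ve tLP_1|_k&\le C|\ve|^2h^C,\\
\label{uEst}
|t\pa u|_k+|v|_k+t|Q|_k+t|Y|_k+t|\cR|_k&\le C|\ve|h^C .
\end{align}
\end{lm}
\begin{proof}
For $\varphi$ vanishing in $s\ge R$, the norm
$\sum_{|\alpha|+|\beta|\le k}\|\pa_x^\alpha O^\beta\varphi(t)\|_{L^2(s\ge-S)}$
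is equivalent to $\|t\varphi(t)\|_{H^k(\Pi)}$, uniformly in $t\ge t_0$.
The energy inequality in $\cD$ and Moser's estimate on $\Pi$ give
$$
\|t\pa u(t)\|_{H^k(\Pi)}\le C|\ve|
+C\int_{t_0}^t\|\pa u(t')\|_{L^\infty(s\ge-S)}\|t'\pa u(t')\|_{H^k(\Pi)}\,dt' .
$$
Gronwall's lemma and Sobolev's inequality yield $|t\pa u|_k\le C|\ve|h^C$;
higher time derivatives are recovered from the equation.
Thus $|\dal z|_k\le C|\ve|^2h^Ct^{-2}$, and the same energy inequality gives
the bound for $t\pa z$. Integration in $r$ from $s=R$ gives the bound for
$rz$. We then integrate
$\uL L(rz)=r^{-1}\bigl(\Delta_\omega z+F(r\pa u)\bigr)$ along incoming rays,
starting from $s=R$ or $t=t_0$, to bound $L(rz)$. The remaining estimates
follow from \eqref{LinZone} and \eqref{DefR}.
\end{proof}

\section{The nonlinear radiation field}\label{Rad}
If $\cR$ were absent from \eqref{Ric}, then
$$
\Phi=\frac{P}{1+haP}
$$
would be constant on outgoing rays. In general we have
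\begin{equation}\label{PhiEq}
\frac1{1+haP}=1-ha\Phi,\quad P=\frac\Phi{1-ha\Phi},\quad
\pa_h\Phi=(1-ha\Phi)^2\cR .
\end{equation}
We study $\Phi$ for complex $\ve$. Fix a closed disc $\cK\subset\C$ with real
center and rightmost point $1/\tau_*$, which contains the range of $a\cF_1$
and has $0$ in its interior. Put
$$
d(h)=\dist(1/\ve,h\cK).
$$
If $\cK$ has center $c_0$ and radius $\varrho>|c_0|$, then
$d(h)=|1/\ve-hc_0|-h\varrho$ as long as it is positive. So $d(0)=1/|\ve|$ and
$-C\le d'\le-1/C$. Whenever $d(h)\ge1$, it follows that
\begin{equation}\label{dProp}
|\ve|\le\frac1{d(h)},\quad |\ve|h\le C,\quad
\int_0^h\frac{dh'}{d(h')}\le C\log\frac{d(0)}{d(h)}\le C\log(1+Ch).
\end{equation}
For $B\ge2$, let $\cU_h$ consist of $0$ and all $\ve\ne0$ with $d(h)>B-1$.
These sets are open discs in $\C$, and they shrink as $h$ increases.

\begin{prop}\label{Complex}
Let $B$ be sufficiently large. If $h_*\ge h_0$ and $\ve\in\cU_{h_*}$, then
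$u$ exists in $\cD\cap\{h\le h_*\}$. There $u$ and $\Phi$ are holomorphic in
$\ve$, the estimates \eqref{LogHyp}--\eqref{uEst} hold, and
\begin{equation}\label{PhiEst}
|P|\le C,\qquad |\Phi|\le C|\ve|,\qquad |\pa_h\Phi|_k\le C_k|\ve|h^{C_k}e^{-h}.
\end{equation}
The constants are independent of $h_*$ and $\ve$.
\end{prop}
\begin{proof}
Let $\ve\ne0$. We use a continuity argument for the bound
$t|\pa u|\le2K/d(h)$, where $K$ is a large constant depending only on $u_1$
and $S$. This bound holds near $t=t_0$. As long as it holds, \eqref{dProp}
allows us to apply Lemma~\ref{LogLoss}, with constants independent of $B$.
Note that $|\ve|\le1/(B-1)$ is as small as we wish.

Put $K_1=1+\sup_\cD(|P_1|+|Y_1|)$. On a given outgoing ray, as long as $\Phi$
is defined and $|\Phi|\le K_1|\ve|$, we get from \eqref{PhiEq}
$$
|\pa_h(\Phi-\ve P_1)|\le|\cR-\ve tLP_1|+C|\ve|h|\cR|\le C|\ve|^2h^Ce^{-h}.
$$
Hence $|\Phi-\ve P_1|\le C|\ve|^2$, which improves the bound on $\Phi$.
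By the first identity in \eqref{PhiEq}, $1+haP$ stays away from zero.
So these estimates hold on the whole ray under consideration.
Since $ha\cF_1\in h\cK$, \eqref{LinZone} and \eqref{dProp} give
$$
|1-ha\Phi|\ge|1-\ve ha\cF_1|-Ch\bigl(|\ve|^2+|\ve|e^{-h}\bigr)
\ge|\ve|\bigl(d(h)-C\bigr)\ge\frac{|\ve|d(h)}2
$$
for large $B$. Therefore $|P|\le2K_1/d(h)$. By \eqref{zEst} we also have
$|Y|\le|\ve Y_1|+C|\ve|^2\le K_1/d(h)$. If $K\ge8K_1$, then \eqref{DefY}
yields $t|\pa u|\le K/d(h)$. Together with Lemma~\ref{Cont}, this closes the
argument.

The last bound in \eqref{PhiEst} follows by differentiating
$\pa_h\Phi=(1+haP)^{-2}\cR$ and using \eqref{uEst}, because $(1+haP)^{-1}$ is
bounded. Finally, the solution is obtained in finitely many time steps by
Picard iterations which converge locally uniformly in $\ve$. So it is
holomorphic in $\ve$.
\end{proof}

For small $\ve>0$ we put
$$
h_1=\tau_*(\ve^{-1}-B-1).
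$$
Then $d(h_1)=B+1$, so that $\ve\in\cU_{h_1}$.

\begin{prop}\label{Borel}
The expansion \eqref{DefFj} holds with smooth coefficients. The series
\eqref{DefB} converges near $\zeta=0$, and extends to a holomorphic function
near $[0,\tau_*)$ with values in $C(\Pi)$. As $\ve\to+0$ we have, uniformly
on $\Pi$,
\begin{gather}
\label{Watson} \cF^\ve=\sum_{j=1}^J\ve^j\cF_j+O(\ve^{J+1})\quad\text{for every }J,\\
\label{Match} \cF^\ve=\Phi|_{h=h_1}+O(\ve^{-C}e^{-h_1}).
\end{gather}
\end{prop}
\begin{proof}
Write $\Phi=\sum_{j\ge1}\Phi_j(h,s,\omega)\ve^j$. The disc $\cU_h$ contains
$\{|\ve|\le1/(Ch)\}$. By \eqref{PhiEst} and Cauchy's inequality, $\Phi_j$
converges in every $C^k(\Pi)$ as $h\to\infty$, with an error $O(h^Ce^{-h})$,
where $C$ depends on $j$ and $k$. Call the limit $\cF_j$. On $\cU_h$ we have
$-t\pa_tu=P+O(h^Ce^{-h})$ by \eqref{uEst}. Taking the coefficient of $\ve^j$
in $P=\Phi+ha\Phi^2+(ha)^2\Phi^3+\cdots$, we obtain \eqref{DefFj}.

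Let $\Gamma_h$ be the circle $\{w\in\C;\,\dist(w,h\cK)=B\}$. For a function
$g=\sum_{j\ge1}g_j\ve^j$ holomorphic in $\cU_h$, set
$$
\widehat g(\zeta)=\sum_{j\ge1}g_j\frac{\zeta^{j-1}}{(j-1)!}
=\frac1{2\pi i}\oint_{\Gamma_h}e^{\zeta w}g(1/w)\,dw .
$$
Fubini's theorem and Cauchy's formula outside $\Gamma_h$ show that
\begin{equation}\label{Laplace}
g(\ve)=\int_0^\infty e^{-\zeta/\ve}\,\widehat g(\zeta)\,d\zeta
\quad\text{if $\ve>0$ and } 1/\ve>h/\tau_*+B .
\end{equation}
Let $\Psi=\pa_h\Phi$ and $\phi(\zeta)=\max_{w\in\cK}\operatorname{Re}(\zeta w)$,
so that $\phi(\zeta)=\zeta/\tau_*$ for $\zeta\ge0$. By \eqref{PhiEst},
\begin{equation}\label{PsiHat}
|\widehat\Psi(h;\zeta)|\le Ch^C\exp\bigl(-h+h\phi(\zeta)+B|\zeta|\bigr),
\end{equation}
and $\widehat\Phi(h_0;\zeta)$ obeys the same bound with $h=h_0$. Hence
$$
\cB(\zeta):=\widehat\Phi(h_0;\zeta)+\int_{h_0}^\infty\widehat\Psi(h;\zeta)\,dh
=\lim_{h\to\infty}\widehat\Phi(h;\zeta)
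$$
converges locally uniformly in the open convex set $\{\phi<1\}$, which
contains $[0,\tau_*)$. Its Taylor series at $0$ is \eqref{DefB}, and
$|\cB(\zeta)|\le C(\tau_*-\zeta)^{-C}$ on $[0,\tau_*)$. So the part
$\zeta\ge\tau_*/2$ of the integral in \eqref{DefLambda} is exponentially
small, and Taylor's formula on $[0,\tau_*/2]$ gives \eqref{Watson}.

Put $\sigma=\tau_*-\ve$. By \eqref{Laplace},
\begin{align*}
\cF^\ve-\Phi|_{h=h_1}
={}&\int_0^\sigma e^{-\zeta/\ve}\int_{h_1}^\infty\widehat\Psi(h;\zeta)\,dh\,d\zeta\\
&-\int_\sigma^\infty e^{-\zeta/\ve}\Bigl(\widehat\Phi(h_0;\zeta)
+\int_{h_0}^{h_1}\widehat\Psi(h;\zeta)\,dh\Bigr)d\zeta .
\end{align*}
For $\zeta\ge0$, the definition of $h_1$ turns \eqref{PsiHat} into
$$
e^{-\zeta/\ve}|\widehat\Psi(h;\zeta)|
\le Ch^Ce^{-h_1-\zeta}\exp\bigl(-(h-h_1)(1-\zeta/\tau_*)\bigr).
$$
The last factor is at most $e^{-\ve(h-h_1)/\tau_*}$ in the first integral,
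and at most $e^{\ve h_1/\tau_*}\le e$ in the second. This proves \eqref{Match}.
\end{proof}

From now on $\ve$ is small and positive, and we write
$$
T=\exp(1/\Lambda_\ve).
$$
By \eqref{Watson} and the choice of $S_0$, we have
$\Lambda_\ve=\max_\Pi a\cF^\ve$ and $\log T=\tau_*/\ve+O(1)$. Since $T$ does
not depend on $B$, we can fix $B$ so large that $T/C\le e^{h_1}\le T/2$.
The real function $1-ha\Phi$ does not vanish for $h\le h_1$, so it is
positive. As $y/(1-h_1y)$ is increasing for $y<1/h_1$, \eqref{PhiEq} and
\eqref{Match} imply
\begin{equation}\label{Start}
\frac1{\max_\Pi aP|_{h=h_1}}=\frac1{\max_\Pi a\Phi|_{h=h_1}}-h_1
=\log T-h_1+O(\ve^{-C}T^{-1}).
\end{equation}

\section{Blow-up in the wave zone}\label{BlowUp}
In this section $M=M(\tau)$ is a positive Lipschitz function, a dot denotes
$d/d\tau$, and
$$
\kappa=\kappa_0M^{7/8}
$$
with a parameter $\kappa_0\ge1$. If $M(\tau_1)\ge1/K_0$ and $\dot M\ge M^2/2$,
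then for $\gamma>0$
\begin{equation}\label{IntM}
\int_{\tau_1}^\tau M\,d\tau'\le2\log(K_0M),\qquad
\int_{\tau_1}^\tau M^{1+\gamma}\,d\tau'\le\frac2\gamma M^\gamma .
\end{equation}

\subsection{A perturbed Riccati equation}
The next lemma says that an angular derivative costs only a factor $\kappa$.
It is essential that the exponent $7/8$ is less than $1$.

\begin{lm}\label{Riccati}
For $K_0\ge1$ there are $\eta,K>0$, depending only on $K_0$ and $a$, with the
following property. Let $P$ be a smooth real function on
$[\tau_1,\tau_2]\times\Pi$ with $\pa_\tau P=aP^2+\cR$ and
$M(\tau):=\max_\Pi aP>0$. Assume that
$$
M\ge1/K_0,\quad |P|\le K_0,\quad \|P\|_{C^2}\le\kappa_0
\qquad\text{at }\tau=\tau_1,
$$
and that
\begin{equation}\label{Boot}
\|\cR\|_{C^k}\le\eta M^2\kappa^k\quad(k=0,1,2).
\end{equation}
Then $|\dot M-M^2|\le\max_\Pi|a\cR|\le M^2/2$ almost everywhere, and
$\|P\|_{C^k}\le KM\kappa^k$ for $k=0,1,2$.
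\end{lm}
\begin{proof}
Here constants depend only on $K_0$ and $a$. The function $W=aP$ solves
$\pa_\tau W=W^2+a\cR$. Where $\dot M$ exists, it equals $\pa_\tau W$ at any
maximum point. This proves the first assertion for small $\eta$. In
particular $\dot M\ge(1-C\eta)M^2$ and $\kappa\ge1/C$.
We shall use the following consequence. If $|y|<cM^\gamma$ at $\tau_1$, with
constants $c,\gamma>0$, then at a first time of equality
\begin{equation}\label{Touch}
\pa_\tau|y|\ge(1-C\eta)\gamma M|y| .
\end{equation}

Let $c=2K_0^2$. If $|a(\omega)|\le1/(2c)$, then $|P|=cM$ implies
$\pa_\tau|P|\le(1/2+\eta)M|P|$. So $|P|<cM$ for such $\omega$, by
\eqref{Touch}. For the other $\omega$ we use
$\pa_\tau W\ge-C\eta M^2\ge-\dot M$, which gives $-CM\le W\le M$.
Thus $|P|\le CM$ everywhere.

Let a prime denote differentiation along a unit speed great circle of $S^2$.
Such derivatives control the $C^1$ and $C^2$ norms. We have
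\begin{align*}
\pa_\tau W'&=2WW'+O(\eta M^2\kappa),\\
\pa_\tau W''&=2WW''+2(W')^2+O(\eta M^2\kappa^2).
\end{align*}
Choose $A=A(K_0,a)\ge1$ so that
\begin{equation}\label{Barrier}
|W'|<AM\kappa,\qquad |W''|<3A^2M\kappa^2
\end{equation}
at $\tau_1$, for all $s$ and all great circles. These barriers have the
exponents $\gamma=15/8$ and $\gamma=11/4$. Suppose that there is a first time
at which equality occurs somewhere.

If it occurs in the second inequality, then
$\pa_\tau|W''|\le(8/3+C\eta)M|W''|$ at that point. This contradicts
\eqref{Touch}, since $8/3<11/4$.
If it occurs in the first, then Taylor's formula along the great circle
gives, at that point,
$$
M\ge\sup_{y\in\R}\Bigl(W+AM\kappa y-\frac32A^2M\kappa^2y^2\Bigr)=W+\frac M6 .
$$
Hence $\pa_\tau|W'|\le(5/3+C\eta)M|W'|$. This again contradicts
\eqref{Touch}, since $5/3<15/8$. So \eqref{Barrier} holds throughout.

Finally we differentiate $\pa_\tau P=WP+\cR$. Successively for $k=1,2$ we
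get $\pa_\tau|P^{(k)}|\le M|P^{(k)}|+CM^2\kappa^k$. Both exponents $\gamma$
exceed $1$, so \eqref{Touch} shows that $|P^{(k)}|$ stays below a large
multiple of $M\kappa^k$.
\end{proof}

\subsection{Estimates of the angular energies}
Let $\tau$ be given by \eqref{Tilt}, and let $s_1<R$. On a level surface of
$\tau$, parametrized by $(s,\omega)$, we define
$$
E[\varphi]^2=\int_{s_1}^R\!\int_{S^2}\Bigl(|\pa\varphi|^2
+\lambda t\bigl((L\varphi)^2+r^{-2}|\nabla_\omega\varphi|^2\bigr)\Bigr)r^2\,d\omega\,ds
$$
and $E_k(\tau)=\sum_{|\alpha|\le k}E[O^\alpha u]$.

\begin{lm}\label{Energy}
Let $u$ be a smooth real solution of \eqref{eq} in a region
$\{s\ge s_1,\ \tau_1\le\tau\le\tau_2\}$ contained in $\{r\ge1\}$, with $u=0$
for $s\ge R$. Assume that $M(\tau_1)\ge1/K_0$, $\dot M\ge M^2/2$, and
$$
\|t\pa u\|_{C^k}\le KM\kappa^k\quad(k=0,1).
$$
Then there is $A=A(K,F)$ such that, for every $N$,
$$
\|u\|_{C^N}\le C(N,K,K_0,F)\,E_{N+2}(\tau_1)\,M^A\kappa^{N+2}.
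$$
\end{lm}
\begin{proof}
We integrate the identity
$\pa_t\varphi\,\dal\varphi=\frac12\pa_t|\pa\varphi|^2
-\operatorname{div}(\pa_t\varphi\nabla_x\varphi)$.
On a level surface of $\tau$ we have $dt=\lambda t\,ds$ and
$dr=(1+\lambda t)ds$, so the flux through it is $E[\varphi]^2/2$. The flux
through $s=s_1$ has the favorable sign, and the volume element is
$tr^2d\tau\,ds\,d\omega$. Therefore
$$
E[\varphi](\tau)\le E[\varphi](\tau_1)
+\int_{\tau_1}^\tau\|t\dal\varphi\|_{L^2(r^2ds\,d\omega)}\,d\tau' .
$$
For $|\alpha|=k\ge1$, the Gagliardo--Nirenberg inequality on $S^2$, applied
to $Og$, gives
$$
\|O^\alpha F(g)-2F(g,O^\alpha g)\|_{L^2(S^2)}
\le C_k\|g\|_{C^1}\|g\|_{H^{k-1}(S^2)} .
$$
We take $g=\pa u$. Since $O^\alpha\pa u-\pa O^\alpha u$ is a linear
combination of the $\pa O^\beta u$ with $|\beta|<k$, we obtain
$$
E_k(\tau)\le E_k(\tau_1)
+\int_{\tau_1}^\tau\bigl(C_0KME_k+C_kM\kappa E_{k-1}\bigr)d\tau',
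$$
where $E_{-1}=0$ and $C_0$ depends only on $F$. By Gronwall's lemma,
\eqref{IntM}, and induction on $k$,
$$
E_k(\tau)\le C_kE_k(\tau_1)\kappa^k\exp\Bigl(C_0K\int_{\tau_1}^\tau M\,d\tau'\Bigr)
\le C_kE_k(\tau_1)\kappa^kM^{2C_0K}.
$$

Along a level surface, $d\varphi/ds=\pa_r\varphi+\lambda tL\varphi$ and
$\int(1+\lambda t)r^{-2}ds=\int r^{-2}dr\le1$. Integrating from $s=R$ and
using the Schwarz inequality, we get $\|\varphi\|_{L^2(S^2)}\le E[\varphi]$.
Sobolev's inequality on $S^2$ finishes the proof.
\end{proof}

\subsection{The blow-up time}
\begin{prop}\label{Zone}
There is $C_1>0$ such that $T_\ve\le T+\ve^{-C_1}$ for small $\ve$. Moreover,
there are numbers $T_-$ and $\kappa_0$, with $|T_--T|\le\ve^{-C_1}$ and
$1\le\kappa_0\le\ve^{-C_1}$, such that $u$ exists in $\cD\cap\{t<T_-\}$.
With $\mu(t)=1/\log(T_-/t)$, we have
\begin{equation}\label{ZoneEst}
\|t\pa u\|_{C^k}\le C\kappa_0^k\mu^{1+7k/8},\qquad
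\|Q\|_{C^k}\le\ve\mu^{1+7k/8}\qquad(k=0,1)
\end{equation}
in $\cD\cap\{e^{h_1}\le t<T_-\}$.
\end{prop}
\begin{proof}
\emph{Step 1: The initial surface.}
By \eqref{uEst} we can choose $\kappa_0=\ve^{-C}$ so that
\begin{equation}\label{Kappa0}
\|P\|_{C^2}+\|v\|_{C^2}+t\|Q\|_{C^2}+t\|\cR\|_{C^2}\le\kappa_0
\quad\text{in }\cD\cap\{h\le h_1\}.
\end{equation}
In \eqref{Tilt} we take
$$
\lambda=m/T,\qquad m=\ve^{-n}\ge\ve^{-2}\kappa_0^2 .
$$
The number $n$ will be fixed in Step~2. Until then, constants are independent
of $n$, although the required smallness of $\ve$ may depend on it.
In the coordinates $(\tau,s,\omega)$ we have $\pa_\tau=tL$. Put
$M(\tau)=\max_\Pi aP$.

On $\{\tau=h_1,\ -S\le s\le R\}$ we have $h_1-C\lambda\le h\le h_1$. Since
$P$ and $\pa_hP$ are bounded for $h\le h_1$, \eqref{Start} gives
\begin{equation}\label{Start2}
1/M(h_1)=\log T-h_1+O\bigl((m+\ve^{-C})/T\bigr).
\end{equation}
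So the initial hypotheses of Lemma~\ref{Riccati} hold at $\tau_1=h_1$, with
$K_0$ independent of $\ve$ and $n$. By \eqref{Kappa0}, \eqref{Boot} holds
strictly at $\tau=h_1$. Also, with $s_1=-S$,
\begin{equation}\label{E0}
E_k(h_1)\le\ve^{-C_k}.
\end{equation}
Indeed, by \eqref{uEst} the quantities $rLO^\alpha u=O^\alpha(Q-u)$ and
$\nabla_\omega O^\alpha u$ are $O(\ve^{-C_k}/T)$, while $\lambda t\le T$.

\emph{Step 2: Improvement of \eqref{Boot}.}
Suppose that $u$ is smooth, $M>0$, and \eqref{Boot} holds for
$h_1\le\tau\le\tau'$. Lemma~\ref{Riccati} gives $\dot M\ge M^2/2$ and
$\|P\|_{C^k}\le KM\kappa^k$ for $k\le2$. Hence $\tau'\le h_1+2K_0$, so that
$t$ and $r$ are comparable to $T$.

We integrate
$$
\uL v=-2P,\qquad \uL Q=-2t^{-1}(aP^2+\cR)
$$
along incoming rays, starting from $s=R$ or from $\tau=h_1$. Such a segment
has bounded length, and $\uL\tau\ge2\lambda$ on it. By \eqref{IntM}, the
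integral of $M^{1+\gamma}$ over it is thus at most
$C\min\{M^{1+\gamma},\lambda^{-1}M^\gamma\}$ for $\gamma>0$. Using
\eqref{Kappa0}, we get
\begin{align}
\label{QEst}
\|Q\|_{C^k}&\le C\kappa_0/T+C\kappa^kM\min\{M/T,\,1/m\}&&(k=0,1,2),\\
\label{vEst}
\|u\|_{C^k}&\le C\kappa_0/T+C\kappa^k\min\{M/T,\,1/m\}&&(k=1,2).
\end{align}
In particular $\|Q\|_{C^k}\le C\ve^2M^{1+7k/8}$ for $k\le2$, and
$\|u\|_{C^k}\le C\kappa^k/m$ for $k=1,2$. By \eqref{DefY},
$\|t\pa u\|_{C^k}\le CM\kappa^k$ for $k=0,1$. Lemma~\ref{Energy} and
\eqref{E0} now yield
$$
\|u\|_{C^N}\le\ve^{-C_N}M^{A'+7N/8}
$$
with $A'$ independent of $N$. Fix $N\ge6$ with $2A'/(N-2)\le1/8$.
Interpolating between $C^2$ and $C^N$ when $j=3,4$, we find
$$
\|u\|_{C^j}\le\ve^{-C}m^{-1/2}M^{(7j+1)/8}\qquad(1\le j\le4).
$$
Now fix $n$ so large that $\ve^{-C}m^{-1/2}\le\ve$. Then, for $k\le2$,
$$
\|Y\|_{C^k}\le C\ve M\kappa^k,\qquad
\|\Delta_\omega u\|_{C^k}\le C\ve M^2\kappa^k .
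$$
By \eqref{DefR}, $\|\cR\|_{C^k}\le C\ve M^2\kappa^k$. This improves
\eqref{Boot} for small $\ve$.

Let $\tau^\sharp$ be the supremum of all $\tau'$ as above. It is finite.
Moreover $M\to\infty$ as $\tau\to\tau^\sharp$, because otherwise $\pa u$
would be bounded, and Lemma~\ref{Cont} would let us go further.

\emph{Step 3: The value of $\tau^\sharp$.}
From \eqref{DefR}, \eqref{QEst} and \eqref{vEst} we get
$$
\frac{|\cR|}{M^2}
\le C\Bigl(\frac{\|u\|_{C^2}}{M^2}+\frac{|Q|+\|u\|_{C^1}}M+\frac1T\Bigr)
\le\frac CT\bigl(\kappa_0^2M^{7/8}+\min\{M,T\}\bigr).
$$
Since $|\dot M-M^2|\le\max_\Pi|a\cR|$ and $d\tau\le2M^{-2}dM$, it follows that
$$
\Bigl|\tau^\sharp-h_1-\frac1{M(h_1)}\Bigr|
\le\int_{h_1}^{\tau^\sharp}\Bigl|1-\frac{\dot M}{M^2}\Bigr|\,d\tau
\le\frac CT\bigl(\kappa_0^2+\log T\bigr).
$$
With \eqref{Start2}, this gives $\exp\tau^\sharp=T+O(\ve^{-C})$.

The function $P$ is unbounded in a bounded subset of
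$\{t<\exp\tau^\sharp\}$. Hence $T_\ve\le\exp\tau^\sharp$. Finally, put
$T_-=\exp\bigl(\tau^\sharp-\lambda(R+S)\bigr)$, which is also
$T+O(\ve^{-C})$. If $e^{h_1}\le t<T_-$ and $-S\le s\le R$, then $\tau\ge h_1$
and $\tau^\sharp-\tau\ge1/\mu(t)$. Since $\dot M\ge M^2/2$, we have
$M\le2/(\tau^\sharp-\tau)\le2\mu$. So \eqref{ZoneEst} follows from Step~2.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{ProofMain}
By Proposition~\ref{Zone}, it suffices to prove $T_\ve\ge T_-$ for one value
of $S$. Recall that $T$ is independent of $S$.

\subsection{Estimates in the interior}
\begin{prop}\label{Interior}
For each $N\ge10$ there is $S_N\ge S_0$ with the following property. Let
$S=S_N$, $n\ge1$, and $t_2=(1-\ve^n)T$. For small $\ve$, the problem
\eqref{eq}--\eqref{id} has a smooth solution in
\begin{equation}\label{Region}
\bigl\{(t,x);\ x\in\overline\Omega,\ \ 0\le t\le 11T/10,\ \ (t+r)/2\le t_2+R\bigr\}.
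\end{equation}
In particular $T_\ve>t_2$. For $t\le t_2$ we have, with $C=C(N,n)$,
\begin{equation}\label{IntEst}
\sum_{|\alpha|\le N}\|Z^\alpha\pa u(t)\|_{L^2(\Omega)}\le\ve^{-C},
\qquad \sup_{s\le-S}r|\pa u|_1\le C\ve .
\end{equation}
\end{prop}
\begin{proof}
In this proof $C_N$ denotes constants \emph{independent of $S$ and $n$},
while $C$ may depend on $N$, $S$ and $n$. We put $\rho=(t+r)/2$ and work in
$\{\rho\le t_2+R+1,\ t\le11T/10\}$.

For $t\le t_2+R+S$ we have $t<T_-$ and $\mu\le2\ve^{-n}$. By
Propositions~\ref{Complex} and \ref{Zone}, $u$ exists in $\cD$ for these
times and satisfies \eqref{LogHyp}. Indeed, the times $t\ge e^{h_1}$
contribute at most $C\log(1/\ve)\le C\log h$ to the integral. So
\eqref{zEst} is available.

\emph{Step 1: Extension of $z$ to the interior.}
Let $t_1=2t_0$. For $t\ge t_1$, let $V=V(\rho,\omega)$ be the value of $rz$ at
the point of the cone $s=-S$ with the same $\rho$ and $\omega$. Then
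$\uL V=0$, and $|V|_k+t|LV|_k\le C\ve^2h^C$ for $t/2\le r\le t$. As in
\cite{KK}, we cut off with $\xi=\xi(r/t)$, a smooth function equal to $0$ for
$r/t\le1/2$ and to $1$ for $r/t\ge3/4$. Set $b=\xi V/r$. Since
$r\dal b=L\bigl((\uL\xi)V\bigr)-r^{-2}\xi\Delta_\omega V$, we get
\begin{equation}\label{bEst}
|\pa b|_N+t|\dal b|_N\le C\ve^2h^Ct^{-2}\quad\text{for } r\le t .
\end{equation}

Consider the strip $I=\{-S\le s\le-S+2\}$, and put
$p=P-\ve P_1=-\uL(rz)/2$. By \eqref{Ric}, \eqref{zEst} and
Lemma~\ref{Linear},
$$
|Lp|_{N+1}\le C_Nt^{-1}\bigl(|p|_{N+1}+\ve/S\bigr)^2+C\ve^2h^Ct^{-2}
\quad\text{in } I\cap\cD .
$$
Also $|p|_{N+1}\le C\ve^2$ at $t=t_0$, and $\ve\log t\le2\tau_*$. If $S$ is
large depending only on $N$, and $\ve$ is small, a continuity argument along
outgoing rays gives
\begin{equation}\label{pEst}
|p|_{N+1}\le\ve/S,\qquad
|Lp|_{N+1}\le C_N\ve^2S^{-2}t^{-1}+C\ve^2h^Ct^{-2}.
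\end{equation}
In $I\cap\{t\ge t_1\}$ we have $\xi=1$. In the coordinates $(\rho,s,\omega)$,
where $L=\pa_\rho$ and $\uL=-2\pa_s$, we therefore have
$$
q:=r(z-b)=\int_{-S}^sp(\rho,s',\omega)\,ds' .
$$
So $q$ also satisfies \eqref{pEst}, up to a factor $C_N$. Besides,
$|q|_{N+2}\le C\ve^2h^C$ by \eqref{zEst}.

Fix a smooth function $\chi_0$ equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Put $\chi=\chi_0(s+S)$ and
$$
U=\bigl(1-\chi_0(t-t_1)\bigr)u+\chi_0(t-t_1)\bigl(\ve u_1+b+\chi(z-b)\bigr).
$$
Then $U=0$ on $\pa\Omega$, and $U=u$ if $t\le t_1$ or $s\ge-S+1$. In $I$ we have
$$
r\dal(\chi q/r)=-2\chi'Lq-2\chi Lp-r^{-2}\chi\Delta_\omega q .
$$
For $t_1\le t\le t_1+1$, the function $U-\ve u_1$ is $O(\ve^2)$ with all its
derivatives. Combining these facts with \eqref{bEst} and
Lemma~\ref{Linear}, we find, for $t\ge t_1$ and $s\le-S+2$,
\begin{equation}\label{UEst}
\begin{aligned}
|\pa U|_N&\le C_N\ve t^{-1}\bigl(\jb{s}^{-2}+S^{-1}{\bf 1}_I\bigr)+C\ve^2h^Ct^{-2},\\
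|\dal U|_N&\le C_N\ve^2S^{-2}t^{-2}{\bf 1}_I+C\ve^2h^Ct^{-3}.
\end{aligned}
\end{equation}

\emph{Step 2: Correction of $U$.}
Let $\psi=\chi_0(2-S-s)\,\chi_0(t_2+R+1-\rho)$. For $t_1\le t\le11T/10$ this
function is smooth, with $|\psi|_N\le C_N$. We solve the Dirichlet problem
$$
\dal w=F(\psi\pa U+\psi\pa w)-\psi^2\dal U\quad(t\ge t_1),
\qquad w=0\quad(t\le t_1).
$$
For $w=0$, the right-hand side vanishes to infinite order at $t=t_1$, and
identically in $s\ge-S+1$. So there is a smooth local solution, and it
vanishes for $s\ge-S+1$. On $[t_1,t]\times\Omega$, with $t\le11T/10$, we use
the norms
\begin{align*}
\|g\|_X&=\sum_{|\alpha|\le N}\bigl(\|Z^\alpha g\|_{L^\infty L^2}
+\ve^{1/2}\|\jb{x}^{-1/2}Z^\alpha g\|_{L^2L^2}\bigr),\\
\|g\|_{X'}&=\sum_{|\alpha|\le N}\bigl(\|Z^\alpha g\|_{L^1L^2}
+\|Z^\alpha g\|_{L^\infty L^2}\bigr).
\end{align*}
We have $r\le t$ on the support of $\psi$, and $\ve\log(2+t)\le2\tau_*$.
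Hence \eqref{UEst} gives
$$
\|\psi\pa U\|_X\le C_N\ve S^{-1}+C\ve^2,\qquad
\|\psi^2\dal U\|_{X'}\le C_N\ve S^{-2}+C\ve^2 .
$$
By \eqref{Prod}, $\|F(g)\|_{X'}\le C_N\ve^{-1}\|g\|_X^2$. For small $\ve$,
Lemma~\ref{KSSlemma} thus yields
$$
\|\pa w\|_X\le C_N\ve^{-1}\bigl(\ve S^{-1}+\|\pa w\|_X\bigr)^2 .
$$
If $S=S_N$ is large, a continuity argument shows that $\|\pa w\|_X\le\ve/S$,
and that $w$ exists up to $t=11T/10$.

At each point of \eqref{Region} with $t\ge t_1$, either $\psi=1$ or
$s\ge-S+1$. So $U+w$ is the desired solution. The bounds \eqref{IntEst}
follow from \eqref{uEst} in $\cD$, and from \eqref{UEst}, the estimate for
$w$, and \eqref{Sob} elsewhere.
\end{proof}

\subsection{End of the proof}
Take $S=S_{10}$, and let $T_-$, $\kappa_0$ and $\mu$ be given by
Proposition~\ref{Zone}. Suppose that $T_\ve<T_-$. Let $t_2=(1-\ve^n)T$, where
$n$ will be fixed below, and consider
$$
{\mathcal T}=\{9T/10\le t<T_\ve,\ \ -T/10\le s\le-S\}.
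$$
Note that $t\,d\mu/dt=\mu^2$, that $\mu\ge1$ and $t/2\le r\le t$ in
${\mathcal T}$, and that $\mu(t_2)\ge\ve^{-n}/2$. We claim that
\begin{equation}\label{Claim}
\|r\pa u\|_{C^k}\le\beta\mu^{1+7k/8}\quad(k=0,1)\quad\text{in }{\mathcal T},
\end{equation}
where $\beta\in(0,1)$ is a small constant depending only on $F$. By
\eqref{IntEst}, this holds with $\beta/2$ for $t\le t_2$. Assume that it holds
for $t\le t'$, where $t_2<t'<T_\ve$.

By \eqref{Claim} and \eqref{ZoneEst}, Lemma~\ref{Energy} applies in
$\{s\ge-T/10,\ 9T/10\le t\le t'\}$ with $\lambda=0$ and $M=\mu$, and with
constants independent of $n$. For each $N\ge8$, the energy $E_{N+2}$ at
$t=9T/10$ is at most $\ve^{-C_N}$. This follows from
Proposition~\ref{Interior} with $(N,n)$ replaced by $(N+2,1)$, because the
first bound in \eqref{IntEst} does not refer to $S$. Hence
$$
\|u\|_{C^N}\le\ve^{-C_N}\mu^{A'+7N/8},
$$
where $C_N$ is independent of $n$, and $A'$ is independent of $n$ and $N$.
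In the same region we have $t|\pa u|\le C\mu$. Integrating first in $r$ at
time $9T/10$, and then in $t$, we get $|u|\le C\log(2+\mu)$. Interpolation
between $C^0$ and $C^N$, with a large fixed $N$, gives
$$
\|u\|_{C^j}\le\ve^{-C_2}\mu^{7j/8+1/16}\qquad(j\le3),
$$
with $C_2$ independent of $n$. We now fix $n>16(C_2+1)$. Then, for
$t_2\le t\le t'$ and $k=0,1$,
\begin{equation}\label{AngSmall}
\|u\|_{C^{k+1}}\le\ve\mu^{1+7k/8},\qquad
\|u\|_{C^{k+2}}\le\ve\mu^{2+7k/8}.
\end{equation}
Inserting \eqref{Claim} and \eqref{AngSmall} into \eqref{Null}, we obtain
$$
\|LP\|_{C^k}+\|\uL Q\|_{C^k}\le C_F(\beta^2+\ve)\,t^{-1}\mu^{2+7k/8}
$$
in ${\mathcal T}\cap\{t_2\le t\le t'\}$, where $C_F$ depends only on $F$.

Followed backward, an outgoing ray stays in this set until $t=t_2$, and an
incoming ray stays in it until $t=t_2$ or $s=-S$. At $t=t_2$, the $C^k$ norms
of $P$ and $Q$ are at most $C\ve\mu^{1+7k/8}$, by \eqref{IntEst} and
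\eqref{AngSmall}. On $s=-S$ the same is true for $Q$, by \eqref{ZoneEst}.
Integrating along the rays, and then using \eqref{DefY} and
\eqref{AngSmall}, we arrive at
$$
\|r\pa u\|_{C^k}\le(C_F'\beta^2+C\ve)\mu^{1+7k/8}\le\frac\beta2\,\mu^{1+7k/8},
$$
provided that $4C_F'\beta\le1$ and $\ve$ is small. This proves \eqref{Claim}.

Since $\mu(T_\ve)<\infty$, it follows that $\pa u$ is bounded in
$\{9T/10\le t<T_\ve,\ s\ge-T/10\}$. By Lemma~\ref{Cont}, $u$ is smooth there
up to $t=T_\ve$. The set $\{t\le T_\ve,\ s\le-T/20\}$ lies in \eqref{Region},
so $u$ is smooth there too. The local existence theorem then extends $u$
beyond $T_\ve$, which is absurd. Therefore
$$
T-\ve^{-C_1}\le T_-\le T_\ve\le T+\ve^{-C_1},
$$
and Theorem~\ref{Main} is proved. \qed

\section{Proof of Theorem \ref{Expansion}}\label{ProofExp}
Theorem~\ref{Main} gives $\log T_\ve=1/\Lambda_\ve+O(\ve^{-\nu}e^{-\tau_*/\ve})$.
Since $\Lambda_\ve$ is comparable to $\ve$, \eqref{AllOrders} follows from
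\eqref{Watson}.

Put $b_*=\max_{\Sigma_*}a\cF_2$. On the compact set $[-S_0,R]\times S^2$ we have
$$
\max(a\cF_1+\ve a\cF_2)=\tau_*^{-1}+\ve b_*+o(\ve).
$$
The lower bound is obtained by restricting to $\Sigma_*$. The upper bound
holds because the maximum points accumulate only on $\Sigma_*$ as $\ve\to+0$.
So \eqref{AllOrders} with $J=2$ gives
$\log T_\ve=\tau_*/\ve-\tau_*^2b_*+o(1)$, which is \eqref{Prefactor}.

If $\Sigma_*$ is a single non-degenerate maximum point, the implicit function
theorem shows that $\max\sum_{j=1}^J\ve^{j-1}a\cF_j$ is a smooth positive
function of $\ve$ near $0$, for every $J$. The last assertion then follows
from \eqref{AllOrders}. \qed

\begin{remark}\normalfont
Let us compute $C_*$ in the radial setting of \cite[Theorem~1.2]{KK},
recalled after \eqref{KKbound}. Put $g(s)=sf_1(s\theta)$ for $s>1$. Then
$a\cF_1=cg/4$ for $s>1$, and $a\cF_1\le0$ for $s\le1$. On the ray $r=t+s$
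with $s>1$ we have $r\pa_tu_1=(g(s)+g(s+2t))/2$. By \eqref{Null}, the
coefficient of $\ve^2$ in $P$ is
$$
-\frac c8\int_0^t\frac{\bigl(g(s)+g(s+2t')\bigr)^2}{s+t'}\,dt' .
$$
Its constant term as $t\to\infty$ is $\cF_2$, and we find
$$
C_*=\min_s\ s\exp\Bigl(-\int_0^\infty
\frac{2g(s)g(s+2t)+g(s+2t)^2}{g(s)^2\,(s+t)}\,dt\Bigr),
$$
where $s$ runs over the maximum points of $cg$.
\end{remark}

\end{document}
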